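\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\acl}{\operatorname{acl}}
\newenvironment{pf}{\noindent{\em Proof:}}{\hfill$\Box$\medskip}

\title{Periodic orbits of all periods in outer billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost every periodic orbit of the outer billiard about a piecewise smooth convex curve touches the curve only at corners. In particular, for a smooth curve the periodic points of all periods form a set of measure zero, which is the outer billiard version of Ivrii's conjecture.
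\end{abstract}

\section{Introduction}

The question of how many periodic orbits a billiard can have comes from spectral theory. Ivrii \cite{ivrii} obtained the second term of Weyl's asymptotics for domains in which periodic billiard trajectories have measure zero, and he conjectured that every smooth domain has this property. In the plane the conjecture was proved for period three by Rychlik \cite{rychlik}, with later proofs in \cite{stojanov,vorobets,wojtkowski}, and for period four by Glutsyuk and Kudryashov \cite{gk}. It fails in the wider class of projective billiards \cite{fierobe}.

We consider the same question for the outer billiard, introduced by B.~Neumann and made popular by Moser \cite{moser}. Let $\Gamma\subset\R^2$ be a closed convex curve made of finitely many closed $C^\infty$ arcs. A {\em corner} is a point of $\Gamma$ at which the two one-sided tangents differ. From a point $z$ outside $\Gamma$ draw the supporting ray that has $\Gamma$ on its left. If it meets $\Gamma$ at a single point $\zeta$, put $T(z)=2\zeta-z$. The map $T$ is defined almost everywhere and preserves area. A periodic orbit is a polygon whose sides touch $\Gamma$ at their midpoints.

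Genin and Tabachnikov \cite{gt} stated the analogue of Ivrii's conjecture for $T$ and showed that the set of 3-periodic points has empty interior. Tumanov and Zharnitsky \cite{tz} showed the same for period four, unless four corners of $\Gamma$ form a parallelogram. Tumanov \cite{tumanov} treated orbits of period five and winding number two, and some orbits of period six. For smooth curves of positive curvature, Sharipova \cite{sharipova} proved that the orbits with period and winding number $(2k+1,k)$ or $(2k,k-1)$ have empty interior, and that periods three and four have measure zero. See also the recent problem list \cite{problems}. As far as we know, all other cases were open, starting with convex pentagons. The differential of $T^n$ at a periodic point can be the identity for every $n\ge5$ \cite{sharipova}, so first order arguments cannot settle the question.

Our main result covers all periods.

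\begin{theo}\label{theo:main}
Let $\Gamma\subset\R^2$ be a piecewise smooth convex closed curve. The periodic points whose orbit touches $\Gamma$ at some point other than a corner form a set of measure zero. In particular, if $\Gamma$ has no corners, then the set of all periodic points has measure zero.
\end{theo}

\begin{cor}\label{cor:main}
The set $\{T^nz=z\}$ has positive measure if and only if $n$ is even and this set contains an orbit each side of which passes through a corner and is not tangent to $\Gamma$ there. These corners then satisfy $\zeta_1-\zeta_2+\dots-\zeta_n=0$.
\end{cor}

For $n=4$ the last equation is the parallelogram condition of \cite{tz}.

Theorem \ref{theo:main} follows from Theorem \ref{theo:aux}, which says that a composition of outer billiard maps without cancellations is never a rational map. The next section reduces the problem to this statement. In Section \ref{sec:trans} we use differential algebra to show that all the curves in a rational composition are algebraic. In Section \ref{sec:alg} we exclude algebraic curves by Galois theory. The only result on billiards that we use is a theorem of Glutsyuk and Shustin \cite{gs} on polynomial integrals.

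Several ideas come from elsewhere. The passage from positive measure to a formal identity at a density point is standard in this subject. Continuing a family of periodic orbits until it degenerates is the approach of \cite{gk,glutsyuk}. Our use of K\"ahler differentials follows Ax \cite{ax}, and Lemma \ref{lem:free} is related to Wood's converse of Abel's theorem \cite{wood}. Controlling a tower of Galois groups by its discriminants goes back to Odoni \cite{odoni}, and Theorem \ref{theo:aux} is similar in spirit to Cohen's freeness theorem \cite{cohen}. We make no claim about the classical billiard.

\section{Chains associated with outer billiard}

We choose coordinates so that none of the sides under consideration is vertical. An arc of nonzero curvature is the envelope of its tangent lines $y=mx-h(m)$, where $h''\ne0$. The point of tangency is $\zeta=(h',mh'-h)$.

We need a formal version of this picture. A {\em side} consists of two series $m,s\in\R[[t_1,t_2]]$, with $s\ne0$ and $ds\wedge dm\ne0$ at the origin, and a real formal series $h$ centered at $m(0)$, with $h''(m(0))\ne0$. The side starts at $\zeta-s(1,m)$ and ends at $\zeta+s(1,m)$. If $(x,y)$ is either end, then $y=mx-h$, and so
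\begin{equation}\label{eq:hopf}
dx\wedge dy=s\,ds\wedge dm,\qquad \p_ym=\frac1{x-h'},\qquad \p_xm+m\,\p_ym=0 .
\end{equation}
A {\em chain} is a sequence of points $z_1,\dots,z_{q+1}$, $q\ge1$, where $z_j=(x_j,y_j)$ and $z_{j+1}$ are the start and the end of a side $(m_j,s_j,h_j)$.

The {\em twist} of a side is $k=h''/s^3$. If $s(1,m)=\mu\dot\zeta$ for some parametrization of the curve, then $1/k=\mu^3\det(\dot\zeta,\ddot\zeta)$. Hence $k$ is preserved by affine maps of determinant one and changes sign when the side is reversed. It is positive when the curve lies on the left of the side.

\begin{prop}\label{prop:chain}
Suppose that the set described in Theorem \ref{theo:main} does not have measure zero. Then there is a chain whose twists are positive at the origin and for which $z_{q+1}=\pm z_1+{\rm const}$.
\end{prop}

\begin{pf}
Call a point {\em regular} if its supporting ray either touches $\Gamma$ at an interior point of an arc where the curvature is positive, or passes through a corner and is not tangent there. By Sard's theorem the remaining directions form a closed null set. Hence the regular points form an open set of full measure, on which $T$ is a local diffeomorphism. So almost every orbit consists of regular points.

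For some $n$, therefore, there is a set of positive measure of $n$-periodic points whose orbits are regular and have a midpoint that is not a corner. At a density point of this set the smooth map $T^n-{\rm id}$ vanishes to infinite order. Take the Taylor series of $z,Tz,\dots,T^nz$ at this point. Each step is either a side of positive twist or the reflection in a corner. Delete the reflections one at a time, each time applying the deleted reflection to all later points and curves. This does not change the twists, and at least one side remains.
\end{pf}

\begin{theo}\label{theo:aux}
Suppose that the twists of a chain satisfy $k_a+k_b\ne0$ for all $a,b$. Then $z_{q+1}$ is not a rational function of $z_1$.
\end{theo}

Some condition on the twists is needed. A side can be followed by its reverse, and the maps of concentric homothetic ellipses commute \cite{tab}.

Theorem \ref{theo:main} follows at once from Proposition \ref{prop:chain} and Theorem \ref{theo:aux}. To obtain Corollary \ref{cor:main}, note that near a regular orbit through corners $T^n$ is a product of $n$ point reflections. For odd $n$ each of the finitely many such products has a single fixed point. For even $n$ the product is the translation by $-2(\zeta_1-\zeta_2+\dots-\zeta_n)$, and it is the identity if it has a fixed point.

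\section{Proof of Theorem \ref{theo:aux}: transcendental sides}\label{sec:trans}

\subsection{Differential fields}

Let $\cL$ be the field of fractions of $\C[[t_1,t_2]]$, and let $\cF$ be the $\cL$-span of $\p/\p t_1$ and $\p/\p t_2$. We write $\C(z)$ for $\C(x,y)$ and $\acl$ for algebraic closure. Put
\[
F_j=\C(m_j,h_j,h_j',h_j'',\dots),\qquad E_j=F_j(s_j),\qquad K_{a,b}=E_a\cdots E_b,
\]
and $K_{a,a-1}=\C(z_a)$. By (\ref{eq:hopf}), $K_{a,b}$ is closed under the partial derivatives in the coordinates $z_j$ for $a\le j\le b+1$. Its constants are $\C$. Define $X_j\in\cF$ by $X_jm_j=0$, $X_js_j=1$. It kills $F_j$ and equals $\pm(\p_x+m_j\p_y)$ at either end of side $j$.

Let $d_j\le\infty$ be the transcendence degree of $F_j$ over $\C(m_j)$. It is also the transcendence degree of $E_j$ over $\C(z)$ for either end $z$. The side is {\em algebraic} if $d_j=0$, and {\em transcendental} otherwise. For a transcendental side the coordinates of $\zeta_j$ are algebraically independent, and $m_j$ is transcendental over $\C(z)$ by (\ref{eq:hopf}).

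\begin{prop}\label{prop:trans}
Under the hypothesis of Theorem \ref{theo:aux}, if side $j$ is transcendental, then $m_j$ is transcendental over $K_{1,j-1}$.
\end{prop}

This proves Theorem \ref{theo:aux} when the chain has a transcendental side. Indeed, if $j$ is the last such side, then $z_{j+1}$ is algebraic over $\C(z_{q+1})$. If $z_{q+1}$ were rational in $z_1$, the slope $m_j$ of the line $z_jz_{j+1}$ would be algebraic over $K_{1,j-1}$.

In the rest of this section $d$ is the K\"ahler differential over $\C$, and $\Omega_K$ is the space of differentials of a field $K$. Recall that elements are algebraically independent exactly when their differentials are linearly independent. The {\em contact forms}
\[
\vt_j^{(p)}=dh_j^{(p)}-h_j^{(p+1)}dm_j,\qquad \vt_j=\vt_j^{(0)},
\]
vanish on $\cF$. For $K\supset F_j$ let $N_j\subset\Omega_K$ be their span. Those with $p<d_j$ form a basis of $N_j$. For $Y\in\cF$ preserving $K$, the operator $\nabla_Y=\iota_Yd$ acts on $N_j$ by
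\begin{equation}\label{eq:nabla}
\nabla_Y\big(a\vt_j^{(p)}\big)=(Ya)\,\vt_j^{(p)}+a\,(Ym_j)\,\vt_j^{(p+1)} .
\end{equation}
At the end of a side with $x=h'+\sigma$, $\sigma=\pm s$, we have
\begin{equation}\label{eq:dxdy}
dx=h''dm+\vt^{(1)}+d\sigma,\qquad dy=m\,dx+\sigma\,dm-\vt .
\end{equation}
The part of $dx\wedge dy$ that is odd in $\sigma$ is $-d(\sigma\vt)$. Hence the forms $\omega_j=dx_j\wedge dy_j$ satisfy
\begin{equation}\label{eq:omega}
\omega_{j+1}=\omega_j-2\,d(s_j\vt_j).
\end{equation}

\subsection{Two independence lemmas}

\begin{lem}\label{lem:const}
If a derivation $Y$ of a field preserves a subfield $A$, then $A$ and $\ker Y$ are linearly disjoint over $A\cap\ker Y$. In particular, if $X_bm_a\ne0$, then $F_a$ and $F_b$ are linearly disjoint over $\C$.
\end{lem}

\begin{pf}
Take a shortest linear relation over $A$ among elements of $\ker Y$, make one coefficient equal to 1, and apply $Y$. All the coefficients turn out to lie in $\ker Y$. For the second statement take $A=F_a$ and $Y=X_b/(X_bm_a)$.
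\end{pf}

\begin{lem}\label{lem:free}
Let $C\subset\cL$ contain $\C(x,y)$ and be closed under $\p_x,\p_y$. In some extension of $C$ to which these derivations extend, let $F\supset\C$ be a field that contains $m$ and $h=mx-y$ and is killed by $X=\p_x+m\p_y$. If $m$ is transcendental over $C$, then $F(x)$ and $C$ are linearly disjoint over $\C(x,y)$.
\end{lem}

\begin{pf}
By Lemma \ref{lem:const} it is enough to show that the kernel of $X$ in $C(m)$ is $\C(m,h)$. Let $A$ and $B$ be the kernels of $\p_y$ and $\p_x$ in $C$. Suppose that $Xf=0$, and expand $f=\sum_{k\ge k_0}f_km^{-k}$. Then $\p_yf_{k_0}=0$ and $\p_yf_{k+1}=-\p_xf_k$. So each $f_k$ is killed by a power of $\p_y$ and lies in $A[y]$. Hence the rational function $f$ is defined over $A(y)$. Expansion at $m=0$ shows in the same way that it is defined over $B(x)$.

By Lemma \ref{lem:const}, $A$ and $B$ are linearly disjoint over $\C$. Since $x\in A$ and $y\in B$, this gives $A(y)\cap B(x)=\C(x,y)$. So $f\in\C(x,y,m)=\C(m,h)(x)$, and on this field $X=d/dx$.
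\end{pf}

\subsection{Expansions near the curve}\label{sec:puiseux}

Fix a transcendental side and one of its ends $z=(x,y)$. We drop the index and change the sign of $s$ if necessary, so that $x=h'+s$. Let $C\supset\C(z)$ be a field that is algebraically independent from $E$ over $\C(z)$, and let $\tau$ be a transcendence basis of $C$ over $\C(z)$. Put $\kappa=\acl F(\tau)$. Let $\cP$ be the field of Puiseux series in $s$ over $\kappa$, and $v$ the order in $s$. Since $CE$ is algebraic over $F(\tau)(s)$, we can embed $\acl(CE)$ in $\cP$.

The residue of $z$ is $\zeta$, whose coordinates are algebraically independent. Hence $v$ is trivial on $\acl C$, and $\acl C\subset\kappa[[s]]$ by Hensel's lemma.

Call a derivation {\em tame} if it kills $s$ and maps $F$ and $\tau$ into $\kappa[[s]]$. A tame derivation extends to $\kappa$, and then term by term to $\cP$, and it does not lower $v$. Suppose that $C$ is closed under $\p_x,\p_y$, and put
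\[
X=\p_x+m\p_y,\qquad D=h''X+s\,\p_y .
\]
Then $Xm=Ds=0$ and $Xs=Dm=1$. So $D$ and $X-\p/\p s$ are tame. Thus $\p_x,\p_y$ extend to $\cP$, and
\begin{equation}\label{eq:orders}
v(Xf)=v(f)-1,\qquad v(\p_yf)=v(f)-2\qquad\mbox{if }v(f)\ne0 .
\end{equation}

Near the curve two tangent lines through $z$ merge. The next lemma exploits the exchange of these lines.

\begin{lem}\label{lem:flip}
Let $C\subset\cL$ contain $\C(z)$ and be closed under $\p_x,\p_y$, and let $m$ be transcendental over $C$. If $f\in\acl(CE)$ and $v(\p_y^pf)\ge0$ for all $p\ge0$, then $f\in\acl C$.
\end{lem}

\begin{pf}
The construction above applies by Lemma \ref{lem:free}. The formal equation $h(m+\varepsilon)-h(m)=x\varepsilon$ has a solution $\varepsilon=2s/h''+\dots\in F[[s]]$. Put
\[
\beta g=\sum_p\frac{\varepsilon^p}{p!}\,\frac{d^pg}{dm^p}\quad(g\in F),\qquad \beta\tau=\tau,\qquad \beta s=x-\beta h'=-s+O(s^2).
\]
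By Hensel's lemma $\beta$ extends to an embedding $\kappa\to\kappa[[s]]$ that is the identity modulo $s$. After a choice of roots of $\beta s$ it extends to an endomorphism of $\cP$ that preserves $v$ and residues. It fixes $x$, $y$ and $\tau$, and hence $\acl C$. The slope $m'=\beta m$ satisfies $y=m'x-\beta h$, so (\ref{eq:hopf}) holds for it with $\beta h'$ in place of $h'$. Therefore $\beta$ commutes with $\p_x,\p_y$ on $CE$, and so on $\acl(CE)$.

All the derivatives $\p_y^p(\beta f-f)=\beta\p_y^pf-\p_y^pf$ have positive order. By (\ref{eq:orders}) this forces $\beta f=f$.

We claim that $m'$ is transcendental over $CE$. Otherwise it is algebraic over $E$, because $m'\in F((s))$ and $\tau$ is algebraically independent over $F((s))$. Differentiating gives $\beta F\subset\acl E$. But $\p_x+m'\p_y$ kills $\beta F$ and does not kill $m$, so $\beta F$ is algebraically independent from $F$ by Lemma \ref{lem:const}. This is impossible, since $\beta F$ has transcendence degree at least two, while $E=F(s)$.

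By Lemma \ref{lem:free}, $\beta E$ is now algebraically independent from $CE$ over $\C(z)$. Since $f$ is algebraic over both $CE$ and $C\cdot\beta E$, it is algebraic over $C$.
\end{pf}

\subsection{A shortest dependent chain}

Suppose that Proposition \ref{prop:trans} is false. Choose $a\le j$, with $j-a$ minimal, such that side $j$ is transcendental and $m_j$ is algebraic over $K_{a,j-1}$. Then $a<j$ and side $a$ is transcendental. We renumber so that $a=1$, and put
\[
K=K_{1,j},\qquad C=K_{2,j-1}.
\]
By minimality and Lemma \ref{lem:free}, $E_k$ is algebraically independent from $K_{1,k-1}$ over $\C(z_k)$ for each $k<j$. Also $K$ is algebraic over $K_{1,j-1}$. Therefore
\begin{equation}\label{eq:sum}
\Omega_K=\langle dx_2,dy_2\rangle\oplus N_1\oplus\dots\oplus N_{j-1},\qquad N_j\subset N_1\oplus\dots\oplus N_{j-1},
\end{equation}
and $\Omega_C$ spans all the summands except $N_1$. In particular $m_1$ is transcendental over $C$. By minimality so is $m_j$. Lemma \ref{lem:free} then shows that $CE_j$ has transcendence degree $d_j$ over $C$, so $d_j\le d_1$.

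\begin{lem}\label{lem:distinct}
We have $X_jm_1\ne0$ and $d_1<\infty$. Some side $i$ with $1<i<j$ is transcendental.
\end{lem}

\begin{pf}
Suppose that $X_jm_1=0$, so that $X_1$ and $X_j$ are proportional. Then $X_1z_j$ is parallel to $(1,m_j)$ and $X_1m_j=0$, whence $\det(X_1z_j,X_1^2z_j)=0$. In the coordinates $z_2$ this is a cubic equation for $m_1$ with coefficients in $C$, so all its coefficients vanish. The tensor $\det(\p_az_j,\p_b\p_cz_j)$ is symmetric, because the map $z_2\mapsto z_j$ has Jacobian one. Hence this tensor vanishes, and the map is affine. It takes the line of side 1 to the line of side $j$, and so it takes envelope to envelope. It also takes the end $z_2$ of side 1 to the start $z_j$ of side $j$. Thus $k_j=-k_1$, contrary to the hypothesis.

Since $m_j\notin\acl C$, formula (\ref{eq:dxdy}) shows that $\vt_j$ has a nonzero component $\sum_{p\le r}a_p\vt_1^{(p)}$ in $N_1$, with $a_r\ne0$. Like $\vt_j$, this component is killed by $\nabla_{X_j}$. By (\ref{eq:nabla}), $\vt_1^{(r+1)}$ is a combination of the preceding contact forms. So $d_1<\infty$.

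If the sides $2,\dots,j-1$ were all algebraic, then $N_j\subset N_1$. This is impossible, since $F_1$ and $F_j$ are algebraically independent by Lemma \ref{lem:const}.
\end{pf}

Apply Section \ref{sec:puiseux} to side 1, its end $z_2$ and the field $C$. Write $s=s_1$ and $\nabla=\nabla_D$. By (\ref{eq:dxdy}) and (\ref{eq:sum}), $\Omega_K$ has the basis $dm_1$, $ds$, $\vt_k^{(p)}$ with $k<j$, $p<d_k$. We write $\equiv$ when the difference of two forms has coefficients of positive order in this basis.

\begin{lem}\label{lem:nu}
There is a form $\nu\in N_j$ such that
\begin{equation}\label{eq:nu}
\nu\equiv-h_1''\vt_1-2\sum_{k=2}^{j-1}\nabla(s_k\vt_k).
\end{equation}
\end{lem}

\begin{pf}
If $v$ were trivial on $E_j$, all derivatives of $m_j$ would have order at least 0, and Lemma \ref{lem:flip} would give $m_j\in\acl C$. So there is a nonzero $f\in E_j$ with $v(f)>0$. Put
\[
\nu=\iota_D\omega_j-\frac{Df}{Xf}\,\iota_X\omega_j+\frac s{Xf}\,df .
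\]
This is a combination of $dx_j$, $dy_j$ and $df$. It vanishes on $X$ and $D$, since $\omega_j(X,D)=s$. Hence $\nu\in N_j$.

By (\ref{eq:dxdy}), the forms in $\Omega_C$ have coefficients in $\kappa[[s]]$. So the derivations dual to our basis are tame, except for $X$, which is dual to $ds$. Thus the coefficients of $df$ have order at least $v(f)-1$. Together with (\ref{eq:orders}) this gives $\nu\equiv\iota_D\omega_j$. Finally, $\iota_D\omega_2\equiv-h_1''\vt_1$ by (\ref{eq:dxdy}), and (\ref{eq:nu}) follows from (\ref{eq:omega}).
\end{pf}

Since $D$ is tame, we may apply $\nabla$ to (\ref{eq:nu}). The residues of the $N_1$-components of $\nabla^p\nu$, $p<d_1$, are linearly independent. As $d_j\le d_1$, these forms are a basis of $N_j$. Express $\nabla^{d_1}\nu$ in this basis. Comparing $N_1$-components, we see that the coefficients have order at least 0 and residues in $F_1$.

Now let $i$ be the first transcendental side with $1<i<j$. Comparing $N_i$-components and taking residues, we obtain
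\begin{equation}\label{eq:ode}
\Big(\nabla^{d_1}+\sum_{p<d_1}c_p\nabla^p\Big)\nabla(s_i\vt_i)=0,\qquad c_p\in F_1 .
\end{equation}

\subsection{The transversal case}

We now work in the residue field $\kappa$, with the derivation induced by $D$. We identify $E_i$ with its image in $\kappa$ and drop the index $i$. Thus $s=s_i$ and $(x,y)=z_i$. Put $A=\acl F_1\subset\kappa$.

The sides $2,\dots,i-1$ are algebraic, so $x,y\in A$, and $A$ is algebraically independent from $E_i$ over $\C(x,y)$. The derivation $D$ preserves $A$. Also $(Dx,Dy)\ne0$, because $D\zeta_1\ne0$ and the map $z_2\mapsto z_i$ has Jacobian one. By (\ref{eq:hopf}),
\begin{equation}\label{eq:rho}
Dm=\frac\rho s,\qquad Ds=\frac{h''\rho}s-Dx,\qquad\mbox{where }\rho=m\,Dx-Dy .
\end{equation}
Apply the construction of Section \ref{sec:puiseux} again, this time to side $i$, with $A$ in place of $C$. Denote the new order by $w$. It is trivial on $A$ and on $F_i$, and $w(s)=1$.

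Suppose that $w(\rho)=0$. The derivation $sD-(h''\rho-sDx)\,\p/\p s$ is tame, so $D$ lowers every nonzero order by exactly 2. By (\ref{eq:nabla}) the same is true of $\nabla$. Hence $\nabla^p(s\vt)$ has order $1-2p$ for every $p$, which contradicts (\ref{eq:ode}).

\subsection{The degenerate case $w(\rho)>0$}

Here $Dx\ne0$, and the $w$-residue of $P=Dy/Dx\in A$ equals $m$. The residues of $A$ and $F_i$ are algebraically independent over $\C(\zeta_i)$. Therefore $P=P(x,y)$ is an algebraic function, and $m=P(\zeta_i)$. So the curve of side $i$ satisfies the algebraic equation $dy/dx=P(x,y)$, and $d_i=1$. Likewise the field $\acl\C(x,y)=\acl\C(\zeta_1)$ is closed under $D/Dx$. Hence it contains $F_1$, and $d_1=1$.

Write $\vt_k^{(1)}=\lambda_k\vt_k$ with $\lambda_k\in F_k$, for $k=1,i$. Let $a_1\vt_1$ and $a_i\vt_i$ be the components of $\nu$ in $N_1$ and $N_i$, and put $g=a_i/a_1\in K$. The line $N_j=K\nu$ is preserved by the operators (\ref{eq:nabla}), so
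\begin{equation}\label{eq:g}
Yg=g\,(\lambda_1Ym_1-\lambda_iYm_i)\qquad\mbox{for all }Y\in\cF .
\end{equation}
By (\ref{eq:nu}) and (\ref{eq:rho}), the $v$-residue of $g$ is
\begin{equation}\label{eq:gbar}
\bar g=\frac{2Dx}{h_1''}\left(\frac{(h''+\lambda s)(m-P)}s-1\right).
\end{equation}
We have $(x,y)=\zeta_i-s(1,m)$, and differentiation of $m=P(\zeta_i)$ gives $h''(P_x+mP_y)=1$ at $\zeta_i$. So Taylor's formula gives $m-P=s/h''+O(s^2)$. Hence $w(\bar g)>0$.

We claim that $g=0$. Suppose not. Let $k>i$ be a transcendental side, $k<j$, such that $g\in\acl K_{1,k}$. By (\ref{eq:g}), all derivatives of $g^{\pm1}$ in the coordinates $z_k$ lie in $g^{\pm1}K_{1,k-1}$. So Lemma \ref{lem:flip}, for side $k$, applies to $g$ or to $g^{-1}$, and $g\in\acl K_{1,k-1}$. Repeating this argument, we get $g\in\acl K_{1,i}$.

Next, $X_1m_i\ne0$, since otherwise $m_i$ would be the slope of $X_1z_i$ and would lie in $K_{1,i-1}$. So $F_1$ and $F_i$ are linearly disjoint. As $K_{1,i}$ has transcendence degree four, $g$ is algebraic over $F_1F_i$, say of degree $r$. Let $\p_1,\p_i\in\cF$ be dual to $dm_1,dm_i$. The norm $G\in F_1F_i$ of $g$ satisfies $\p_1G=r\lambda_1G$ and $\p_iG=-r\lambda_iG$. Specialize to complex numbers the finitely many elements of $F_i$ that occur in $G$. This gives a nonzero $G_1\in F_1$ that satisfies the first equation. In the same way we get a nonzero $G_i\in F_i$ that satisfies the second. Then $g^r/(G_1G_i)$ is a constant. Both $v$ and $w$ are trivial on $F_1$ and $F_i$, so $w(\bar g)=0$. This contradiction proves the claim.

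Thus $\bar g=0$, that is,
\begin{equation}\label{eq:mobius}
\frac1{m-P(x,y)}=\frac{h''}s+\lambda .
\end{equation}
In particular $P\in E_i$. Lemma \ref{lem:free}, with $C=\C(x,y,P)$, shows that $P$ is rational. By (\ref{eq:mobius}) it has degree at most one on the generic line $y=mx-h$. So $P=U/V$ with affine functions $U$ and $V$.

Evaluate $U$ and $V$ at $\zeta_i$, and let a prime denote $d/dm$. Then $U=mV$, and a direct substitution shows that the left side of (\ref{eq:mobius}) equals $h''/s-V'/V$. Hence $\lambda=-V'/V$. If $\zeta_i=(\xi,\eta)$, then $V\vt=U\,d\xi-V\,d\eta$, and
\[
d(V\vt)=(V'+\lambda V)\,dm\wedge\vt=0 .
\]
So $U\,d\xi-V\,d\eta$ is the differential of a nonconstant polynomial in $\xi,\eta$, and this polynomial is constant along the curve of side $i$. Then side $i$ is algebraic. This contradiction proves Proposition \ref{prop:trans}.

\section{Proof of Theorem \ref{theo:aux}: algebraic sides}\label{sec:alg}

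From now on every $h_j$ is algebraic. It therefore converges and describes a real arc of an irreducible complex algebraic curve that is not a line. We write $f\sim g$ in $K$ if $fg$ is a nonzero square in the field $K$. A point is {\em generic} if its coordinates are algebraically independent.

\subsection{Steps and discriminants}

Let $\gamma$ be such a curve and $d$ its class. Through a generic point $z$ pass $d$ tangent lines. Each gives an {\em edge}, which joins $z$ to its reflection in the point of tangency. The field of an edge is generated by its two ends. By the monodromy theorem for generic line sections \cite[Ch.~III, \S1]{acgh}, applied to the dual curve, the Galois group of the $d$ edges over $\C(z)$ is $S_d$. Let $\delta_\gamma$ be the squarefree polynomial for which $\sqrt{\delta_\gamma(z)}$ generates the quadratic subfield of the splitting field. It is the product of the equation of $\gamma$ and, possibly, linear factors. Indeed, two tangents merge simply along $\gamma$, and any other branching comes from a singular branch of the dual curve.

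The class is two exactly when $\gamma$ is a conic. Then $\gamma=\{Q=c\}$, and in suitable affine coordinates an edge is given by a map $T_u$ that preserves $Q$:
\begin{align}
Q&=xy, & u^2&=1-Q/c, & x&\mapsto\frac{1+u}{1-u}\,x, \label{eq:central}\\
Q&=y-x^2, & u^2&=c-Q, & x&\mapsto x+2u . \label{eq:parabola}
\end{align}
In (\ref{eq:parabola}) the coordinates can be taken real. The conics with the same $Q$ form a {\em pencil}, and their maps commute. For a given conic the twist is a constant multiple of $u^{-3}$.

Group each maximal run of consecutive sides on conics of one pencil into a {\em block}. Since $k_a+k_b\ne0$, two sides of a block on the same conic have the same $u$. So the block is a map $T_{u_1}^{n_1}\cdots T_{u_r}^{n_r}$, with distinct conics $\{Q=c_i\}$ and all $n_i\ge1$. Its field is $\C(z,u_1,\dots,u_r)$, with group $(\Z/2)^r$ over either end $z$.

A {\em step} is a block or an edge of a curve of class $d\ge3$. From now on the word edge refers only to such curves. A {\em reduced chain} is a sequence of steps, starting at a generic point, in which consecutive blocks belong to different pencils and no edge is followed by its own reverse. Our chain is reduced, again because $k_a+k_b\ne0$. The reverse of a reduced chain is reduced.

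We renumber so that step $k$ goes from $z_k$ to $z_{k+1}$. Its field is $E_k$, and $K_{a,b}$ is defined as before. Let $\Sigma_k(z)$ be the Galois closure of $E_k$ over an end $z$. The {\em discriminants} of a step are $\delta_\gamma$ for an edge, and the nonempty products of distinct $Q-c_i$ for a block. An edge is {\em repeated} if the previous step is an edge of the same curve. Apart from this case, consecutive steps have no common discriminant.

Let $K$ be a field containing $z_k$ and the previous step. We call step $k$ {\em full} over $K$ if the group of $\Sigma_k(z_k)K$ over $K$ is $(\Z/2)^r$ for a block, $S_{d-1}$ for a repeated edge, and $S_d$ for any other edge. In that case every nontrivial Galois subextension contains a quadratic one, and the quadratic ones are given by the discriminants. The subextension $E_kK$ contains a quadratic one only for a block or a repeated edge of class three.

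\begin{prop}\label{prop:alg}
Consider a reduced chain of $b\ge1$ steps. Let $\varphi$ be a nonconstant squarefree polynomial. If step 1 is a block, assume that $Q$ is nonconstant on some component of $\{\varphi=0\}$. Let $f\in\C(z_{b+1})$; if $b\ge2$ and step $b$ is an edge of class three, we also allow $f\in E_b$. Then $\varphi(z_1)\not\sim f$ in $K_{1,b}$.
\end{prop}

The condition on $\varphi$ holds for any discriminant of a step that precedes step 1 in a reduced chain. We prove the proposition by induction on $b$. So we fix $b$ and {\em assume it for all chains of fewer than $b$ steps}.

\begin{lem}\label{lem:full}
In a reduced chain of at most $b+1$ steps, let $a<c$. Then step $c$ is full over $K_{a,c-1}$. It is also full over $\Sigma_a(z_{a+1})K_{a+1,c-1}$, unless $c=a+1$ and step $c$ is repeated.
\end{lem}

\begin{pf}
The case $c=a+1$ with a repeated edge is clear. Otherwise we use induction on $c-a$, in both directions along the chain. Over $K_{a+1,c-1}$ the splitting fields of the steps $a$ and $c$ then have the full groups. If they were not linearly disjoint, they would share a quadratic subfield. So $\varphi(z_{a+1})\sim\psi(z_c)$ in $K_{a+1,c-1}$ for discriminants $\varphi,\psi$ of these steps. For $c=a+1$ this is impossible because the discriminants differ. For $c>a+1$ it contradicts the induction hypothesis.
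\end{pf}

Once Proposition \ref{prop:alg} is proved, Lemma \ref{lem:full} holds for all reduced chains, and Theorem \ref{theo:aux} follows. Indeed, the last step has a conjugate, over the field of the previous steps, with a different end point. For an edge we take another edge, and for a block we change the sign of $u_1$. So the end point of the chain does not lie in this field, which contains $\C(z_1)$.

\subsection{Two lemmas on a single curve}

We use the following theorem.

\begin{theo}[Glutsyuk and Shustin {\cite[Theorem 1.5]{gs}}]\label{theo:gs}
Let $\gamma\subset\R^2$ be a $C^4$ immersed arc that does not lie in a line. Suppose that a nonconstant polynomial takes equal values at any two points of a tangent line of $\gamma$ that are symmetric about the point of tangency. Then $\gamma$ lies in a conic.
\end{theo}

\begin{lem}\label{lem:descent}
Let $\gamma$ have class $d\ge3$, and put $\delta=\delta_\gamma$. Let $z',z''$ be the far ends of two edges at a generic point $z$, and let $Y$ be the field generated by these edges. Then in $Y$:

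(a) $\varphi(z')\varphi(z'')\not\sim1$ for every nonconstant squarefree polynomial $\varphi$;

(b) $\delta(z')\delta(z'')\not\sim\delta(z)$.
\end{lem}

\begin{pf}
In case (b) put $\varphi=\delta$. Consider the surface of pairs $(\zeta,s)$, with $\zeta$ in a small enough Zariski open subset of $\gamma$, and the maps $\pi_\pm=\zeta\pm s(1,m)$. They are \'etale for $s\ne0$ and are exchanged by $\sigma:s\mapsto-s$. On this surface we consider only curves that dominate $\gamma$ and differ from $\{s=0\}$. Let $B=\{\varphi=0\}$, and let $\cD$ be the set of such curves in $\pi_-^{-1}(B)$. The order of $\varphi\circ\pi_-$ is one on the curves of $\cD$ and zero on the others.

Suppose that the statement fails. Let two different curves have the same image under $\pi_+$. In case (b) assume that this image is not contained in $B$. Since $S_d$ is doubly transitive, $Y$ is the function field of the off-diagonal part of the fiber square of $\pi_+$. So $Y$ has an unramified divisor lying over both curves. Comparing orders along it, we see that either both curves belong to $\cD$ or neither does.

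Let $B'$ be the union of $B$ and the closure of $\pi_+(\cD)$. By what we have just shown, the curves in $\pi_+^{-1}(B')$ are exactly those of $\cD\cup\sigma\cD$. This set is $\sigma$-invariant. Restrict the reduced equation of $B'$ to a generic tangent line. We get a polynomial in $s$ whose nonzero roots are simple and symmetric, and whose order at $s=0$ is 0 or 2. So it is even in $s$. Theorem \ref{theo:gs} applies to the real arc of $\gamma$ and to the real or imaginary part of this equation. Hence $\gamma$ is a conic, a contradiction.
\end{pf}

\begin{lem}\label{lem:three}
Let $\gamma$ have class three, and let $z',z'',z'''$ be the far ends of the edges at a generic point $z$. Then $\Pi=\delta_\gamma(z')\delta_\gamma(z'')\delta_\gamma(z''')$ is not a square in the splitting field.
\end{lem}

\begin{pf}
We have $\Pi\in\C(z)$, so we must show that $\Pi\not\sim1$ and $\Pi\not\sim\delta_\gamma$ in $\C(z)$.

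First consider the three models $y^2=x^3$, $y=x^3$ and $xy^2=1$. In suitable homogeneous coordinates their tangent lines are $w_3t^3+w_1t+w_0=0$, and the line at infinity is $w_3=0$, $w_0=0$ and $w_1=0$ respectively. Here $\delta_\gamma=w_3(4w_1^3+27w_0^2w_3)$. Parametrize a tangent line by
\[
(w_3:w_1:w_0)=(1:(p-1)t^2:-pt^3).
\]
On it the function $J=w_1^3/(w_0^2w_3)$ equals $(p-1)^3/p^2$. The point of tangency is $p=-2$, and the other zeros of $\delta_\gamma$ are $p=1/4$ and $p=\infty$. The reflection is the projective involution that fixes $p=-2$ and the point at infinity $p_\infty$. We find:
\[
\begin{array}{c|c|c|c}
\mbox{model}&p_\infty&\mbox{images of the other finite zeros}&\mbox{values of }J\\ \hline
y^2=x^3&\infty&-17/4&-9261/1156\\
y=x^3&0&-1/5,\ \ -1&-216/5,\ \ -8\\
xy^2=1&1&5/2,\ \ -1/2&27/50,\ \ -27/2
\end{array}
\]
In each row the values of $J$ are distinct and differ from $0$, $\infty$ and $-27/4$. Along the corresponding level curve of $J$ exactly one factor of $\Pi$ vanishes, to first order, and $\delta_\gamma(z)$ does not vanish. This proves the lemma for the models.

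In general, $\gamma$ is a sextic with nine cusps, a quartic with three cusps, or a cuspidal cubic. In the first two cases the cusps are not collinear, by B\'ezout's theorem. In the last case, if the cusp and the flex are both at infinity, then $\gamma$ is the third model. So we may assume that $\gamma$ has a finite cusp or a finite flex. All three tangents through this point coincide. Take affine coordinates centered there, and rescale by $(\varepsilon^2x,\varepsilon^3y)$ or by $(\varepsilon x,\varepsilon^3y)$. As $\varepsilon\to0$, the curve, the three edges and the normalized $\delta_\gamma$ converge to those of the first or the second model. So the leading weighted homogeneous parts of $\Pi$ and $\delta_\gamma$ are those of the model. The leading part of a square is a square, and the lemma follows.
\end{pf}

\subsection{Squares along a chain}

\begin{lem}\label{lem:square}
Consider a reduced chain of $c\le b$ steps, and let $g$ be a square in $K_{1,c}$.

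(a) If $g$ is a nonsquare of $\C(z_1)$, then step 1 is a block, and $g\sim\psi(z_1)$ in $\C(z_1)$ for one of its discriminants $\psi$.

(b) If step 1 is an edge of class three and $g$ is a nonsquare of $E_1$, then step 2 is a block or a repeated edge, and $g\sim\psi(z_2)$ in $E_1$ for one of its discriminants $\psi$.
\end{lem}

\begin{pf}
Let $k$ be the first index for which $g$ is a square in $K_{1,k}$. By Lemma \ref{lem:full}, step $k$ is a block or a repeated edge of class three, and $g\sim\psi(z_k)$ in $K_{1,k-1}$ for one of its discriminants. If $k>1$ in (a), or $k>2$ in (b), this contradicts the induction hypothesis for the reversed chain $k-1,\dots,1$.
\end{pf}

\begin{lem}\label{lem:pairs}
Consider a reduced chain of $c\le b$ steps. Let step 1 be an edge with at least three conjugates over $K_{2,c}$, and let $Y$ be generated by it and a second conjugate. Let $1\le l\le c$, with $l\ge2$ if step 2 is repeated. Let $a\in K_{1,l}$, and let $a'$ be the corresponding conjugate of $a$ over $K_{2,l}$. If $aa'$ is a square in $YK_{2,c}$, then it is a square in $YK_{2,l}$.
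\end{lem}

\begin{pf}
Otherwise let $k>l$ be the first index for which $aa'$ is a square in $YK_{2,k}$. By Lemma \ref{lem:full}, step $k$ is full over $M=\Sigma_1(z_2)K_{2,k-1}$. So $aa'\sim\psi(z_k)$ in $M$ for a discriminant $\psi$ of step $k$, and $\psi(z_k)$ is not a square in $M$. Let $a''$ correspond to a third conjugate edge. The group of $M$ over $K_{2,k-1}$ is the full symmetric group of the conjugate edges, so also $a'a''\sim\psi(z_k)$ and $a''a\sim\psi(z_k)$. Multiplying the three relations gives $1\sim\psi(z_k)$, a contradiction.
\end{pf}

We also need an elementary identity. Let $g\in B(\sqrt\delta)$ have conjugate $g'$ over $B$, and suppose that $gg'\sim\psi$ in $B$, where $\psi$ is not a square in $B$. Then $a=g+g'+2\sqrt{gg'}$ lies in $B(\sqrt\psi)$, and
\begin{equation}\label{eq:dihedral}
ga=\big(g+\sqrt{gg'}\big)^2,\qquad {\rm Norm}_{B(\sqrt\psi)/B}\,a=(g-g')^2\sim\delta .
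\end{equation}
The norm of $a\delta$ is in the same square class as the norm of $a$.

\subsection{The induction step for an edge}

Suppose now that Proposition \ref{prop:alg} fails for a chain of $b$ steps:
\begin{equation}\label{eq:fail}
\varphi(z_1)\sim f\quad\mbox{in }K_{1,b}.
\end{equation}
Note that $f\in K_{2,b}$. We first treat the case where step 1 is an edge of a curve $\gamma$ and has at least three conjugates over $K_{2,b}$. Put $\delta=\delta_\gamma$.

Let $z_1'$ be the far end of a second conjugate edge, and let $Y$ be the field of the two edges. By (\ref{eq:fail}), $\varphi(z_1)\varphi(z_1')$ is a square in $YK_{2,b}$. By Lemma \ref{lem:descent}(a) it is not a square in $Y$. So Lemma \ref{lem:pairs} shows that step 2 is repeated and that this product is a square in $YE_2$.

The field $YE_2$ is generated over $Y$ by one of the $d-2$ remaining edges, which are permuted by $S_{d-2}$. It contains a quadratic subextension only if $d=4$. So $d=4$, and $\varphi(z_1)\varphi(z_1')\sim\delta(z_2)$ in $Y$. By Lemma \ref{lem:descent}(b), $\varphi$ is not proportional to $\delta$. Up to this point we have used only that $f\in K_{2,b}$.

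By double transitivity, $\varphi(z_1)\varphi(z_3)\sim\delta(z_2)$ in $K_{1,2}$. Hence $\delta(z_2)\sim\varphi(z_3)f$ in $K_{1,b}$. The same holds in $K_{2,b}$, since $K_{1,b}$ is a cubic extension of it. Step 2 has class four, so $\varphi(z_3)f\in K_{3,b}$. Now apply the argument of the two previous paragraphs to the chain $2,\dots,b$, with $\delta$ in place of $\varphi$. It shows that $\delta$ is not proportional to $\delta$, which is absurd.

By Lemma \ref{lem:full}, two cases remain, and in both the first step is built from quadratic extensions.

\subsection{Degenerate cases}

\subsubsection{Steps 1 and 2 are edges of one curve of class three}

Let $\delta$ be the discriminant of this curve, and let $z_1,z_1',z_3$ be the far ends of the three edges at $z_2$. Then $K_{1,b}=K_{2,b}(\sqrt{\delta(z_2)})$. Taking norms in (\ref{eq:fail}), we see that $\varphi(z_1)\varphi(z_1')\in E_2$ is a square in $K_{2,b}$. By Lemma \ref{lem:descent}(a) it is not a square in $E_2$. So Lemma \ref{lem:square}(b) gives
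\begin{equation}\label{eq:class3}
\varphi(z_1)\varphi(z_1')\sim\psi(z_3)\quad\mbox{in }E_2,
\end{equation}
where $\psi$ is a discriminant of step 3, and this step is a repeated edge or a block.

Suppose that step 3 is repeated, so that $\psi=\delta$. Apply to (\ref{eq:class3}) the automorphism of $K_{1,2}$ that exchanges $z_1'$ and $z_3$, and multiply the two relations. We get $(\varphi\delta)(z_1')\,(\varphi\delta)(z_3)\sim1$ in $K_{1,2}$. By Lemma \ref{lem:descent}(a), $\varphi$ is proportional to $\delta$. Then (\ref{eq:class3}) contradicts Lemma \ref{lem:three}.

Suppose that step 3 is a block. Then $f\in K_{3,b}$. By (\ref{eq:dihedral}) there is an element $a\in E_2(\sqrt{\psi(z_3)})$ whose norm to $E_2$ is $\sim\delta(z_2)$, and such that $a\sim f$ in $K_{1,b}$. After multiplying $a$ by $\delta(z_2)$ if necessary, we have $a\sim f$ in $K_{2,b}$.

Step 2 has three conjugates over $K_{3,b}$. Take a second one, with far end $z_2'$. Let $Y$ be the field of the two edges, and let $a'$ be the corresponding conjugate of $a$. Then $aa'$ is a square in $YK_{3,b}$, and so in $YE_3$ by Lemma \ref{lem:pairs}. Apply an automorphism of $YE_3$ over $Y$ that changes the sign of $\sqrt{\psi(z_3)}$, and multiply. We find that $\delta(z_2)\delta(z_2')$ is a square in $YE_3$. By Lemma \ref{lem:pairs} it is a square in $Y$. This contradicts Lemma \ref{lem:descent}(a).

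\subsubsection{Step 1 is a block}

The maps of the block commute. So we may choose any of its conics $\gamma$ and apply the corresponding power $T_u^n$ first. Put $z'=T_u^nz_1$, and let $R$ be the field of the rest of the chain, which starts at $z'$. Then $f\in R$, and $K_{1,b}=R(u)$ is quadratic over $R$.

We regard $\C(z_1,u)=\C(z',u)$ as the function field, over $\C(u)$, of the punctured line in case (\ref{eq:central}), or of the line in case (\ref{eq:parabola}). The coordinate on it is $x$. Its closed points lie over the plane curves on which $Q$ is nonconstant. Let $\alpha$ and $\beta$ be the involutions that change the sign of $u$ and fix $z_1$ and $z'$ respectively. The map $S=\beta\alpha$ acts as $T_u^{\pm2n}$, so it has no periodic closed points.

For a function $g$, let $\cD(g)$ be the finite set of closed points at which $g$ has odd order. Take a curve in the plane of $z'$ on which $Q$ is nonconstant. The norm $g\cdot\beta g$ has odd order along it exactly when two closed points lie over it and just one of them is in $\cD(g)$. The same holds for $\alpha$ and the plane of $z_1$.

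The set $\cD=\cD(\varphi(z_1))$ is nonempty and $\alpha$-invariant. Choose an $S$-orbit that meets it. Let $e$ be the first point of this orbit in $\cD$, and let $e'=S^ke$, $k\ge1$, be the successor of the last one. Then
\[
e\in\cD,\quad \beta e\notin\cD,\qquad e'\notin\cD,\quad \beta e'\in\cD .
\]
So the norm $\varphi(z_1)\cdot\beta\varphi(z_1)\in\C(z')$ has odd order along the curves below $e$ and $e'$.

By (\ref{eq:fail}) this norm is a square in $R$. By Lemma \ref{lem:square}(a) it is $\sim\psi(z')$, where $\psi$ is a discriminant of the first step of the remaining chain, and that step is a block. This block cannot belong to the pencil of $\gamma$, since $Q$ is nonconstant on the two curves. Hence $z'=z_2$, step 2 is a block, and $e,e'$ lie over conics of its pencil.

Two closed points lie over each of these conics, so $u$ is a rational function on it. As $u^2$ is a quadratic polynomial, $u$ is the restriction of an affine function. Thus each of $e,e'$ has an equation of the form $u=\ell_0+\ell_1x+\ell_2y$.

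In case (\ref{eq:central}) this equation reads
\[
\ell_1x^2+(\ell_0-u)x+\ell_2c(1-u^2)=0 .
\]
The product of its nonzero roots $x$ has order 0 or 1 at $u=1$. But $S^k$ changes this order by at least 2. So this case is impossible.

Hence $\gamma$ is a parabola, and we may take $c=0$. The equation reads $\ell_2(x^2-u^2)+\ell_1x+\ell_0=u$. If $\ell_2\ne0$, the sum of its roots is constant, whereas $S^k$ adds to it a nonzero multiple of $u$. So $\ell_2=0$, and $e$ has the form $x=\eta u+x_0$. It lies over the parabola
\begin{equation}\label{eq:eta}
\gamma':\quad y=x^2-(x-x_0)^2/\eta^2 .
\end{equation}
The point $e'$ has the same form, with $\eta\pm4nk$ in place of $\eta$. The two parabolas are in one pencil, so $\eta\pm4nk=-\eta$. Thus $\eta$ is a nonzero even integer. On no other conic of the pencil of $\gamma'$ is $x^2-y$ a square, so $\psi$ is the equation of $\gamma'$.

It remains to exclude this configuration, and we do so by going one step further. By (\ref{eq:dihedral}) there is an element $a\in\C(z_2,\sqrt{\psi(z_2)})$ whose norm to $\C(z_2)$ is $\sim\delta_\gamma(z_2)$. As before, we may assume that $a\sim f$ in $K_{2,b}$. Also $f\in K_{3,b}$.

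Repeat the construction above for step 2 and its conic $\gamma'$, and let $u,n,z',\alpha,\beta,S$ now refer to this step. Take real coordinates in which $\gamma'$ is $y=x^2$. By (\ref{eq:eta}), $\gamma$ becomes
\[
y=x^2-(x-x_0)^2/\mu^2,\qquad \mu^2=1-\eta^2<0 .
\]
Since $a\cdot\alpha a\sim\delta_\gamma(z_2)$, the set $\cD(a)$ contains exactly one point whose image under $\alpha$ is outside $\cD(a)$. For a suitable sign of $\mu$, this is the point $e_0$ given by $x=\mu u+x_0$ in the coordinates $z_2$.

Let $e$ be the first point of the $S$-orbit of $e_0$ that lies in $\cD(a)$. Then $\alpha\beta e\notin\cD(a)$. In the coordinates $z'$ the point $e$ is $x=\mu'u+x_0$, where $\mu'-\mu$ is an odd multiple of $2n$. The involution $\beta$ changes the sign of the imaginary part of this parameter, so $\beta e\ne e_0$. Therefore $\beta e\notin\cD(a)$. It follows that $a\cdot\beta a$ has odd order along the parabola
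\[
y=x^2-(x-x_0)^2/\mu'^2 .
\]
This parabola is not real, because $\mu'$ has nonzero real and imaginary parts.

On the other hand, $a\sim f$ implies that $a\cdot\beta a$ is a square in the field of the chain that starts at $z'$. By Lemma \ref{lem:square}(a), it is then, up to a square, a product of equations of conics that occur in the chain. All of these conics are real. This contradiction completes the proof of Proposition \ref{prop:alg}, and hence of Theorems \ref{theo:aux} and \ref{theo:main}. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{problems} B. Albach et al., Open problems in billiards and quantitative symplectic geometry, arXiv:2602.12896.

\bibitem{acgh} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, {\em Geometry of Algebraic Curves, I}, Springer, 1985.

\bibitem{ax} J. Ax, On Schanuel's conjectures, Ann. of Math. 93 (1971), 252--268.

\bibitem{cohen} S. D. Cohen, The group of translations and positive rational powers is free, Quart. J. Math. 46 (1995), 21--93.

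\bibitem{fierobe} C. Fierobe, Examples of projective billiards with open sets of periodic orbits, Discrete Contin. Dyn. Syst. 44 (2024), 3287--3301.

\bibitem{gt} D. Genin, S. Tabachnikov, On configuration spaces of plane polygons, sub-Riemannian geometry and periodic orbits of outer billiards, J. Mod. Dyn. 1 (2007), 155--173.

\bibitem{glutsyuk} A. Glutsyuk, On quadrilateral orbits in complex algebraic planar billiards, Moscow Math. J. 14 (2014), 239--289.

\bibitem{gk} A. Glutsyuk, Yu. Kudryashov, No planar billiard possesses an open set of quadrilateral trajectories, J. Mod. Dyn. 6 (2012), 287--326.

\bibitem{gs} A. Glutsyuk, E. Shustin, On polynomially integrable planar outer billiards and curves with symmetry property, Math. Ann. 372 (2018), 1481--1501; arXiv:1607.07593.

\bibitem{ivrii} V. Ivrii, The second term of the spectral asymptotics for a Laplace--Beltrami operator on manifolds with boundary, Funct. Anal. Appl. 14 (1980), 98--106.

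\bibitem{moser} J. Moser, Is the solar system stable?, Math. Intelligencer 1 (1978), 65--71.

\bibitem{odoni} R. W. K. Odoni, The Galois theory of iterates and composites of polynomials, Proc. London Math. Soc. 51 (1985), 385--414.

\bibitem{rychlik} M. Rychlik, Periodic points of the billiard ball map in a convex domain, J. Differential Geom. 30 (1989), 191--205.

\bibitem{sharipova} A. Sharipova, Ivrii's conjecture for some cases in outer and symplectic billiards, arXiv:2402.18782.

\bibitem{stojanov} L. Stojanov, Note on the periodic points of the billiard, J. Differential Geom. 34 (1991), 835--837.

\bibitem{tab} S. Tabachnikov, Commuting dual billiard maps, Geom. Dedicata 53 (1994), 57--68.

\bibitem{tumanov} A. Tumanov, Scarcity of periodic orbits in outer billiards, arXiv:1706.03882.

\bibitem{tz} A. Tumanov, V. Zharnitsky, Periodic orbits in outer billiard, arXiv:math/0608529.

\bibitem{vorobets} Ya. Vorobets, On the measure of the set of periodic points of a billiard, Math. Notes 55 (1994), 455--460.

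\bibitem{wojtkowski} M. Wojtkowski, Two applications of Jacobi fields to the billiard ball problem, J. Differential Geom. 40 (1994), 155--164.

\bibitem{wood} J. A. Wood, A simple criterion for local hypersurfaces to be algebraic, Duke Math. J. 51 (1984), 235--237.

\end{thebibliography}

\end{document}
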